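\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4}
\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}\def\F{{\mathbb F}}\def\PP{{\mathbb P}}
\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}\def\cO{{\mathcal O}}\def\cU{{\mathcal U}}
\def\ord{\operatorname{ord}}\def\End{\operatorname{End}}
\def\fr#1{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{remark}[subsection]{Remark}

\title{Isolated $\Gamma$-evaluations and complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
Let $\beta=(a,b,c)$ be a triple of rational numbers with $c\notin\Z_{\le0}$, and let
$$F(\beta\,|\,z)=F(a,b,c\,|\,z)=\sum_{n\ge0}\frac{(a)_n(b)_n}{(c)_n\,n!}\,z^n$$
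be the Gauss hypergeometric function, continued analytically. Now and then its value at an algebraic point has a closed form. For instance,
\begin{equation}\label{family}
F\big(2t,2t+\tfrac13,t+\tfrac56\,\big|\,-\tfrac18\big)=\Big(\frac{16}{27}\Big)^t\,
\frac{\Gamma(t+\frac56)\Gamma(\frac23)}{\Gamma(t+\frac23)\Gamma(\frac56)}
\end{equation}
for all $t$, see \cite{BF}. Another example, due to Beukers and Wolfart \cite{BW}, is
\begin{equation}\label{isolated}
F\big(\tfrac1{12},\tfrac5{12},\tfrac12\,\big|\,\tfrac{1323}{1331}\big)=\tfrac34\sqrt[4]{11}.
\end{equation}
The second formula has no free parameter. We ask whether such isolated evaluations keep appearing as the denominators of $a,b,c$ grow, or whether in the end everything comes from a family like the first.

Formula \eqref{family} is explained by contiguity. For a non-zero \emph{shift vector} $\gamma=(k,l,m)\in\Z^3$ there is a relation
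$$F(\beta+\gamma\,|\,z)=R_\gamma(\beta,z)F(\beta\,|\,z)+Q_\gamma(\beta,z)F'(\beta\,|\,z)$$
with rational coefficients. Following Ebisu \cite{Eb} and Beukers and Forsg{\aa}rd \cite{BF}, we call the quadruple $(\beta,z)$ \emph{admissible} for $\gamma$ if $Q_\gamma(\beta+t\gamma,z)=0$ for all $t$. The main theorem of \cite{BF} then evaluates $F(\beta+t\gamma\,|\,z)$ as a product of $\Gamma$-functions, an exponential and a periodic factor. Ebisu tabulated many admissible quadruples. Iwasaki \cite{Iw} and Iwasaki and Kusakabe \cite{IwK} found arithmetic restrictions on formulas with a free parameter. These works do not say whether an isolated evaluation has to belong to such a family.

Formula \eqref{isolated} is explained by complex multiplication (CM). We call $\beta$ \emph{non-resonant} if none of $a,b,c-a,c-b$ is an integer, and we call the least common denominator $N$ of $a,b,c$ its \emph{level}. By Euler's integral, $F(\beta\,|\,z)$ is a period of an abelian variety $A(\beta,z)$ of dimension $\varphi(N)$, divided by a value of the Beta function. We say that $z\ne0,1$ is a \emph{CM point} for $\beta$ if $A(\beta,z)$ has complex multiplication. Wolfart \cite{Wo} used W\"ustholz's theorem on periods to link algebraic values of $F$ with CM points. For \emph{fixed} $\beta$ a great deal is known. Arithmetic triangle groups have infinitely many CM points and give many evaluations, see \cite{BW,Ya} and, recently, \cite{Bh}. For any other infinite monodromy group the number of CM points is finite. This goes back to Cohen and W\"ustholz \cite{CW} and Edixhoven and Yafaev \cite{EY}, and in full it follows from the Andr\'e--Oort conjecture, proved by Tsimerman \cite{Ts}. Those results leave room for new isolated CM points at every level.

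Our main result, Theorem \ref{main}, is uniform in $\beta$ and $z$. Call $\beta$ \emph{dihedral} if two of $1-c$, $c-a-b$, $a-b$ lie in $\frac12+\Z$. In that case $F$ is an elementary function. The theorem gives an absolute constant $N_0$ with the following property.

\medskip
\emph{Let $\beta$ be non-resonant, not dihedral, and of level greater than $N_0$. An algebraic number $z\ne0,1$ is a CM point for $\beta$ if and only if $(\beta',z)$ is admissible for some $\beta'\in\beta+\Z^3$ and some shift vector.}
\medskip

\noindent There is no restriction on the degree or the height of $z$. So beyond a bounded level the contiguity method finds every CM point. As a consequence it accounts for all algebraic values of $F$ there, and for all evaluations by Beta values (Corollary \ref{values}). Outside the finite and arithmetic monodromy groups it misses only finitely many CM points altogether (Corollary \ref{finite}).

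The idea of the proof is as follows. Complex multiplication singles out two lines in each eigenspace of the de Rham cohomology. Frobenius respects these pairs of lines, and every Hodge line belongs to one of them. When $N$ is large, the conjugates $u\beta$ fill out a line or a larger affine subspace, both in the real and in the $p$-adic sense. We can then move a conjugate by a real amount while keeping it fixed modulo $p^2$, and Frobenius turns such a movement into a contiguity shift. Hence among three contiguous Euler kernels two must be proportional modulo $p$, and this is admissibility modulo $p$. Most of the work goes into showing that $z$ is unramified at $p$ and is the only CM point in its residue disc. That step is what makes the result independent of $z$.

Several ingredients are borrowed. Obstructions modulo $p^2$ to complex multiplication go back to Dwork and Ogus \cite{DO}. De Jong and Noot \cite{dJN} and Moonen \cite{Mo} applied them to cyclic covers, where they exclude Shimura subvarieties of positive dimension. The continuity of Frobenius in the parameters is Dwork's Boyarsky principle \cite{Dw}. Lemma \ref{descent} is modelled on the theory of the canonical subgroup \cite{Ka2}, and the ramified points that we have to exclude resemble Gross's quasi-canonical liftings \cite{Gr}.

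We have not computed $N_0$, and we do not enumerate the admissible quadruples. We also point out that present transcendence theory derives complex multiplication only from \emph{linear} relations between periods. That an arbitrary expression in $\Gamma$-values forces a CM point is predicted by Grothendieck's period conjecture, and it is not proved here.

In Section \ref{kernels} we fix notation and show that admissible quadruples give CM points. Section \ref{conjugates} describes the conjugates of $\beta$ and selects a prime. Sections \ref{discs} and \ref{uniqueness} deal with residue discs, and Section \ref{admissibility} contains the main theorem. The applications are in the last section.

\section{Euler kernels and curves}\label{kernels}
From now on $\beta$ is non-resonant of level $N$. We write $\fr{x}$ for the fractional part, taken coordinatewise for vectors. The Euler kernel is
$$K(\beta,z,x)=x^{b-1}(1-x)^{c-b-1}(1-zx)^{-a}.$$
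At the points of $S=\{0,1,1/z,\infty\}$ the form $K\,dx$ has, with respect to logarithmic differentials, the exponents
$$\alpha=(\alpha_1,\dots,\alpha_4)=(b,\ c-b,\ 1-a,\ 1+a-c).$$
They have sum $2$ and none is an integer. We use $\beta$ and $\alpha$ interchangeably. The shift $\gamma$ adds $(\gamma_1,\dots,\gamma_4)=(l,m-l,-k,k-m)$ to $\alpha$. Up to signs and integers, $1-c$, $a-b$, $c-a-b$ are the three sums $\alpha_1+\alpha_j$.

Work over a ring in which $z(1-z)$ is invertible, and let $\alpha$ be any $4$-tuple whose sum is a given integer $s$. The bundle $\cO(-s)$ on $\PP^1$ has a unique connection with logarithmic poles along $S$ and residues $\alpha_i$. We call it $\cL(\alpha)$ and write $D(\alpha)$ for its first logarithmic de Rham cohomology. We need two facts.
\begin{enumerate}
\item[(D1)] If $s=2$, then $D(\alpha)$ is free of rank two. It is an extension of $H^1(\cO(-2))$ by the \emph{Hodge line} $H^0(\Omega^1(\log S)(-2))$, which is spanned by $K\,dx$. The derivative $\partial_zK\,dx$ spans the quotient, because its local primitive at $1/z$ has a simple pole with invertible coefficient.
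\item[(D2)] Raising $\alpha_i$ by one gives a subsheaf of $\cL(\alpha)$. If $\alpha_i$ is invertible, the inclusion induces an isomorphism on cohomology, since the quotient complex is multiplication by $\alpha_i$.
\end{enumerate}

Let $s=2$, let $\gamma$ be a shift vector, and put $\alpha'=\alpha+\min(0,\gamma)$. Its sum is $2-r$ with $r\ge1$. So $D(\alpha')$ is the cokernel of the connection on global sections, which maps polynomials of degree $\le r-2$ to polynomials of degree $\le r$. Add to the matrix of this map the two columns that represent $K(\beta)dx$ and $K(\beta+\gamma)dx$, and let $P_\gamma(\beta,z)$ be the determinant. It is a polynomial with integer coefficients whose degree and logarithmic height are bounded by a fixed power of $1+|\gamma|$. Over a field, if $D(\alpha)\to D(\alpha')\leftarrow D(\alpha+\gamma)$ are isomorphisms, then the two Hodge lines coincide exactly when $P_\gamma=0$. In the language of Euler kernels \cite[Section 4]{BF}, admissibility therefore means
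$$P_\gamma(\beta+t\gamma,z)=0\quad\text{for all }t.$$
We take this as the definition, so that $c\in\Z_{\le0}$ need not be excluded.

Let $X$ be the smooth projective model of
$$y^N=x^{Nb}(1-x)^{N(c-b)}(1-zx)^{-Na}.$$
Let $A=A(\beta,z)$ be the part of its Jacobian on which the covering group acts through primitive characters, see \cite{Wo}. It is a direct factor up to an isogeny of degree dividing a power of $N$, and it depends only on $\beta$ modulo $\Z^3$. The group $H_1(A,\Q)$ has dimension two over $\Q(\zeta_N)$. Over a ring containing $1/N$ and $\zeta_N$ the de Rham cohomology of $A$ is the sum of the eigenspaces
$$H_u=D(\fr{u\alpha}),\qquad u\in(\Z/N\Z)^\times.$$
The holomorphic part of $H_u$ has rank $3-\sum_i\fr{u\alpha_i}$. We call $u$ \emph{indefinite} if this rank is one and \emph{definite} otherwise. A permutation of the four points of $S$ permutes the $\alpha_i$, changes $z$ by an anharmonic substitution, and leaves $A$ unchanged over an algebraically closed field.

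The variety $A$ has complex multiplication if and only if the centralizer of $\Q(\zeta_N)$ in $\End(A)\otimes\Q$ is larger than $\Q(\zeta_N)$. In that case we choose an element $\varepsilon$ of the centralizer with trace zero over $\Q(\zeta_N)$ and $\varepsilon^2\in\Q(\zeta_N)^\times$. It has two eigenlines in each $H_u$, the \emph{CM lines}. For indefinite $u$ the Hodge line is one of them.

\begin{proposition}\label{converse}
If $\beta$ is dihedral, or if $(\beta,z)$ is admissible, then $z$ is a CM point for $\beta$.
\end{proposition}

\begin{proof}
In the dihedral case we may assume $\alpha_1\equiv\alpha_2$, $\alpha_3\equiv\alpha_4$ and $\alpha_1+\alpha_3\equiv\frac12$ modulo $\Z$. Then every $u$ is definite, so every $\Q(\zeta_N)$-linear endomorphism of $H_1(A,\Q)$ respects the Hodge structure.

Suppose that $(\beta,z)$ is admissible for $\gamma$. Let $\cM$ be the $\mathcal D$-module direct image of $\cL(\alpha)$ under
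$$g=x^l(1-x)^{m-l}(1-zx)^{-k}:\ \PP^1\setminus S\longrightarrow{\mathbb G}_m.$$
We use the Mellin transform \cite{LS}. It regards $\cM$ as a module over $\C[t]$ with a shift operator. The space $\cM\otimes\C(t)$ is the twisted cohomology of $K(\beta+t\gamma,z,x)$ and has dimension two, and $\cM/t\cM=H_1$. For any holonomic module $\cM'$ on ${\mathbb G}_m$, the dimension of $\cM'\otimes\C(t)$ equals the Euler characteristic, so it is at most $\dim\cM'/t\cM'$.

Let $\pi:Y\to{\mathbb G}_m$ be the normalization in a Galois closure of $\C(X)/\C(g)$, with group $G$. The module $\pi_+\cO_Y$ is semisimple with endomorphism algebra $\C[G]$. Since $\cL(\alpha)$ has non-trivial monodromy at every point of $S$, the module $\cM$ is a direct summand of it. Admissibility says that $\cM\otimes\C(t)$ contains a line stable under the shift. Hence $\cM=\cM'\oplus\cM''$, where both summands have dimension one over $\C(t)$. The projection onto $\cM'$ acts on $H_1$ with non-zero kernel and non-zero image. It is given by an element of $\C[G]$, and $G$ acts on the Jacobian of the completion of $Y$. Extending this projection by zero on the other $H_u$, we obtain an element of $\End(A)\otimes\C$ that commutes with $\Q(\zeta_N)$ and does not lie in $\Q(\zeta_N)\otimes\C$.
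\end{proof}

\section{Conjugates}\label{conjugates}
In this section and the next three, $\beta$ is not dihedral and $N$ is large. We fix a large absolute constant $C_1$, then a much larger one $C_2$, and we take $N$ large in terms of both. The exponents in expressions $\kappa^{O(1)}$ are absolute and do not depend on $C_1,C_2$.

The vectors $n\in\Z^3$ with $n\cdot\beta\in\Z$ form a lattice of index $N$. We call them \emph{relations}. Put $\kappa_0=\log N$ and $\kappa_{i+1}=\kappa_i^{C_2}$, and let $V_i$ be the real span of the relations of length at most $\kappa_i$. Since $\kappa_3^3<N$, we have $\dim V_3\le2$. So $V_i=V_{i+1}$ for some $i\le2$. Put $\kappa=\kappa_i$, $V=V_i$ and $d=3-\dim V\ge1$.

Choose a basis of $\Z^3$ of size $\kappa^{O(1)}$ whose first $d$ vectors span $\Z^3\cap V^\perp$, and let $M$ be the matrix formed by these $d$ vectors. Then $\beta\equiv\beta(t_1)$ modulo $\Z^3$, where
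$$\beta(t)=\beta^*+Mt,\qquad t_1\in\tfrac1N\Z^d,$$
and $\beta^*\in[0,1)^3$ has a denominator $q\le\kappa^2$ dividing $N$. Let $\cU$ be the group of $u\in(\Z/N\Z)^\times$ with $u\equiv1\bmod q$. For $u\in\cU$ we have $u\beta\equiv\beta(t_u)$ with $t_u=ut_1$, a point defined modulo $\Z^d$. From now on $u$ is always in $\cU$.

A \emph{cell} is a connected component of the set of $t\in\R^d$ for which $\beta(t)$ is non-resonant. It is a convex polytope that, after an integral translation, is given by inequalities with integer coefficients of size $\kappa^{O(1)}$. So it has diameter $\kappa^{O(1)}$ and contains a box of side $\kappa^{-O(1)}$. On a cell $O$ the fractional parts of the exponents agree with an affine function $\alpha_O(t)$. We call $O$ indefinite if their sum is $2$. The corresponding triple $\beta_O(t)$ then lies in $\beta(t)+\Z^3$, and on $O$ it satisfies
\begin{equation}\label{box}
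0<a,\ b,\ c-a,\ c-b<1.
\end{equation}
We fix a primitive vector $\gamma=M\tau$ with $\tau\in\Z^d$, of size $\kappa^{O(1)}$, such that $\gamma_i=0$ only if $\alpha_i$ is constant as a function of $t$. The next lemma is a variant of the interlacing criterion of \cite{BH}.

\begin{lemma}\label{cell}
There is an indefinite cell.
\end{lemma}

\begin{proof}
Otherwise the step function $f(\lambda)=\sum_i\fr{\alpha_i+\lambda\gamma_i}-2$ on $\R/\Z$ takes only the values $\pm1$, away from finitely many points. Its mean is the sum of $\fr{\alpha_i}-\frac12$ over the $i$ with $\gamma_i=0$. There are at most two such $i$, so $f$ takes both values. Let $W_i$ be the set of $\lambda$ with $\alpha_i+\lambda\gamma_i\in\Z$. The jumps of $f$ are given by $-\sum_i\operatorname{sgn}(\gamma_i)1_{W_i}$, and both $2$ and $-2$ occur. So we may assume $\gamma_1,\gamma_2>0>\gamma_3,\gamma_4$.

All jumps are even, so the symmetric differences $W_1\triangle W_2$ and $W_3\triangle W_4$ are equal. The jumps add up to zero, so $W_1\cap W_2$ and $W_3\cap W_4$ are different sets of the same non-zero cardinality. This cardinality is $\gcd(\gamma_1,\gamma_2)=\gcd(\gamma_3,\gamma_4)$, hence $1$. Call the two points $\lambda_1\ne\lambda_2$. Summing $e^{2\pi i\lambda}$ over the symmetric difference gives
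$$(n_1-2)e^{2\pi i\lambda_1}=(n_2-2)e^{2\pi i\lambda_2},$$
where $n_1$ and $n_2$ count the $\gamma_i$ equal to $1$ and to $-1$. Thus $\gamma=(1,1,-1,-1)$, $\alpha_1\equiv\alpha_2$ and $\alpha_3\equiv\alpha_4$. As $\lambda_1\ne\lambda_2$, we get $\alpha_1+\alpha_3\equiv\frac12$, so $\beta$ is dihedral.
\end{proof}

Fix an indefinite cell $O_0$ that meets the unit cube. Let $P(t,z)\in\Z[t,z]$ be the product
\begin{equation}\label{defP}
P_\gamma(\beta_{O_0}(t),z)\ P_\gamma(\beta_{O_0}(t)+\gamma,z)\ P_{2\gamma}(\beta_{O_0}(t),z),
\end{equation}
multiplied by $q$ to the power of its degree. Its degree and logarithmic height are $\kappa^{O(1)}$. If $P\ne0$, let $G(z)\in\Z[z]$ be the primitive greatest common divisor of its coefficients with respect to $t$. After division by $G$ these coefficients have no common root. So the ideal they generate in $\Z[z]$ contains an integer $\rho\ne0$ with $\log|\rho|\le\kappa^{O(1)}$, for instance the resultant of two suitable small integral combinations of them. If $P=0$ we put $\rho=1$.

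The number $N\rho$ has $\kappa^{O(1)}$ prime factors. By Linnik's theorem in the form \cite[Corollary 18.8]{IK}, there are $\gg x/(n^2\log x)$ primes up to $x$ in the class $1\bmod n$, once $x$ exceeds a fixed power of $n$. So we can choose a prime $p$ with
\begin{equation}\label{prime}
\kappa^{C_1}\le p\le\kappa^{2C_1},\qquad p\equiv1\bmod 6q,\qquad p\nmid N\rho.
\end{equation}
This choice does not depend on $z$. Every quantity $\kappa^{O(1)}$ that occurs below, in particular $q$ and $\log N$, is less than $p^{1/100}$. Note that $p\in\cU$.

\begin{lemma}\label{equi}
The points $t_u$, $u\in\cU$, have discrepancy at most $p^{-20}$ in $(\R/\Z)^d$. If $\alpha_i+\alpha_j$ is not constant in $t$ and $0<n\le2p^2$, the same bound holds for the points $nu(\alpha_i+\alpha_j)$ in $\R/\Z$.
\end{lemma}

\begin{proof}
By the Erd\H{o}s--Tur\'an--Koksma inequality it suffices to bound the mean of $e^{2\pi iu\,h\cdot t_1}$ by $p^{-21}$ for all $h\in\Z^d$ with $0<|h|\le p^{25}$. Modulo $\Z$ we have $h\cdot t_1\equiv n\cdot\beta$ for a vector $n\in\Z^3\setminus V$ of length at most $|h|\kappa^{O(1)}$. If $D$ is the denominator of this number, then $Dn$ is a relation outside $V$, so it is longer than $\kappa^{C_2}$. Hence $D\ge\kappa^{C_2/2}$. Detect the condition $u\equiv1\bmod q$ by additive characters. The mean is then at most $q$ times a normalized Ramanujan sum of modulus $D'\ge D/q$. That sum is at most $1/\varphi(D')\le(2q/D)^{1/2}$.
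\end{proof}

We record three consequences. Let $O$ be any cell.
\begin{enumerate}
\item[(C1)] If $t_u\in O$, then $t_{u/p}=(t_u+r)/p$ for any $r\in\Z^d$ with $r\equiv-t_u\bmod p$. Multiplication by $p$ preserves resonance, so $(O+r)/p$ lies in a single cell. Hence $O$ and $t_u\bmod p$ determine the cell of $u/p$. By convexity it is $O$ again if $r/(p-1)\in O$. We call such $r$ the \emph{digits} of $O$. They include all integral points of a box of side $p\kappa^{-O(1)}$.
\item[(C2)] For $j\le5$ and $r\in\Z^d$ there is a $u$ with $t_u\in(O+r)/p^j$. In particular we can prescribe the cell of $u$ together with the residues modulo $p$ of $t_u,t_{u/p},\dots,t_{u/p^3}$.
\item[(C3)] For any cell $O'$ there is a $u$ with $t_u\in O$ and $t_{pu}\in O'$. Indeed $(O'+r)/p\subset O$ for some $r$.
\end{enumerate}
All properties of the cells, of $\gamma$ and of $p$ that are used in the next two sections are preserved when the $\alpha_i$ are permuted.

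\section{Residue discs}\label{discs}
Let $W$ be the ring of Witt vectors of $\overline\F_p$, with Frobenius $\sigma$ and fraction field $L_0$. The only quadratic extension of $L_0$ is $L_1=L_0(\sqrt p)$, and we let $\sigma$ fix $\sqrt p$. We embed $\overline\Q$ in $\overline L_0$ and normalize the valuation by $v(p)=1$. The valuation of a matrix is the least valuation of its entries. We write $x\sim y$ if $v(x/y-1)>0$.

Put $R=W[[w]]$. We consider two kinds of discs, whose points are the $w\in\overline L_0$ with $v(w)>0$. In a \emph{regular} disc $z=z^*+w$, where $z^*\in W$ and $z^*(1-z^*)$ is a unit. The \emph{singular} disc is defined when $c\notin\Z$. In it $z=w^e$, where $e$ is the denominator of $c$. Over a regular disc $A$ is an abelian scheme over $R$.

\begin{lemma}\label{model}
If $c\in\Z$, there is no CM point with $v(z)>0$. If $c\notin\Z$, then $A$ extends to an abelian scheme over the singular disc, and the fibre at $w=0$ has complex multiplication.
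\end{lemma}

\begin{proof}
If $c\in\Z$, the local monodromy at $z=0$ has infinite order. By Abhyankar's lemma the fundamental group of $W[[z]][1/z]$ acts on the $\ell$-adic Tate module through the tame inertia group along $z=0$. The inertia group at a point with $v(z)>0$ maps onto an open subgroup of the latter. So $A$ does not have potentially good reduction there, whereas CM abelian varieties do \cite{ST}.

If $c\notin\Z$, the local monodromy on $H_u$ has the eigenvalues $1$ and $e^{-2\pi iuc}$. It becomes trivial after the substitution $z=w^e$. By the N\'eron--Ogg--Shafarevich criterion, $A$ extends to the complement of the closed point of $\operatorname{Spec}R$. By \cite[Corollary 4]{VZ} such an abelian scheme extends uniquely over any regular local ring of mixed characteristic and dimension two with $p\notin\mathfrak m^p$. The substitution $w\mapsto\zeta_ew$ lifts to the extension. It gives an automorphism of the fibre at $0$ that commutes with $\zeta_N$ and has two distinct eigenvalues on $H_u$.
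\end{proof}

In both kinds of disc, $H_u$ is now a free $R$-module of rank two with a connection. Choose a basis $\omega_u,\theta_u$, where $\omega_u$ spans the Hodge line if $u$ is indefinite. The \emph{slope} of the line through $\omega_u+\xi\theta_u$ is $\xi$. Let $Y_u(w)$ be the matrix whose columns are the horizontal sections, with $Y_u(0)=1$. It has coefficients in $L_0$ and converges on the disc.

We use the Frobenius lift that is $\sigma$ on $W$ and sends $w$ to $w^p$. The crystalline Frobenius is a horizontal map from the pull-back of $H_u$ to $H_{pu}$. Its quotient by $p$ on the Hodge filtration, together with its values on a complement, gives an isomorphism, see \cite{Ma,Ka1}. So up to a scalar its matrix is $U_u(w)\Pi_u$, where $U_u\in GL_2(R)$ and
$$\Pi_u=\operatorname{diag}(p,1)\ \text{ for indefinite }u,\qquad \Pi_u=1\ \text{ for definite }u.$$
Horizontality means that
\begin{equation}\label{frob}
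Y_{pu}(w)=U_u(w)\,\Pi_u\,Y_u^\sigma(w^p)\,\Pi_u^{-1}\,U_u(0)^{-1}.
\end{equation}
Iterating the determinant of this identity shows that $\det Y_u$ is a unit of $R$.

Let $u$ be indefinite, and let $a,b,c$ for the moment be the triple with exponents $\fr{u\alpha}$. Put $\nu_u=1$ in a regular disc and $\nu_u=e|1-c|$ in the singular disc. The periods of $\omega_u$ are $Y_{22}/\det Y$ and $-Y_{21}/\det Y$. Up to a common unit, and a power of $w$ in the singular disc, they solve the hypergeometric equation. From its local exponents we see that $Y_{21}$ vanishes to order $\nu_u$. By (D1) the lower left entry of the connection matrix is invertible in $R$ for a regular disc, and in $R[1/w]$ for the singular disc. So this entry is $w^{\nu_u-1}$ times a unit of $R$, and
\begin{equation}\label{leading}
Y_{21}=\text{unit}\cdot w^{\nu_u}/\nu_u+\cdots.
\end{equation}
Transported to the centre, the Hodge line at $w$ has slope $\xi_u(w)=-Y_{21}(w)/Y_{22}(w)$.

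\begin{lemma}\label{rational}
Let $w$ be a CM point. Transported to the centre, its CM lines are defined over $L_1$, and Frobenius maps the pair in $H_u$ to the pair in $H_{pu}$. In particular $\xi_u(w)\in\PP^1(L_1)$ for indefinite $u$.
\end{lemma}

\begin{proof}
Transport to the centre identifies the de Rham cohomology at $w$ with the crystalline cohomology of the special fibre, compatibly with endomorphisms \cite[Section 2]{BO}. There $\varepsilon$ is $L_0$-linear and commutes with Frobenius, and its square is a scalar on each $H_u$.
\end{proof}

We now follow Frobenius backwards. Given $u$ and $w$, put
$$u_j=up^{-j},\qquad w_j=w^{p^j},\qquad Y_j=Y_{u_j}^{\sigma^j},\qquad \Pi_j=\Pi_{u_j},\qquad \nu_j=\nu_{u_j}.$$
We call $j$ the \emph{depth}, and call it indefinite if $u_j$ is. Suppose that $i<j$ and that all depths strictly between them are definite. Then Frobenius from depth $j$ to depth $i$ is a scalar times $U(w_i)\Pi_j$ for some $U\in GL_2(R)$, and
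\begin{equation}\label{frob2}
Y_i(w_i)=U(w_i)\,\Pi_jY_j(w_j)\Pi_j^{-1}\,U(0)^{-1}
\end{equation}
as power series in $w_i$. If $i$ and $j$ are both indefinite we write $h=U_{22}$. This is a Hasse invariant, and $\ord h$ denotes the order at $0$ of its reduction modulo $p$. When $u$ is indefinite, we let $\Lambda_j(w)$ be the line at depth $j$ and at the point $w_j$ that Frobenius maps to the Hodge line at depth $0$. By \eqref{frob2}, the line $Y_j(w_j)^{-1}\Lambda_j(w)$ is obtained from the line of slope $\xi_u(w)$ by a matrix in $GL_2(L_0)$ that does not depend on $w$.

\begin{lemma}\label{descent}
{\rm(a)} We have $\ord h\le\nu_i$.

{\rm(b)} Let $0$ and $j$ be indefinite depths, and suppose that $\nu_iv(w_i)\le\epsilon<\frac12$ for all indefinite $i<j$. Then the slope of $\Lambda_j(w)$ has valuation at least $1-\epsilon$.
\end{lemma}

\begin{proof}
The second column of $U$ is the Frobenius image of a basis vector, so it is horizontal modulo $p$. If $\ord h>0$, then $U_{12}$ is a unit, and horizontality gives $h'\equiv w^{\nu_i-1}\cdot\text{unit}$ modulo $(p,h)$. This proves (a).

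For (b) we use induction on $j$, starting from slope $0$ at $j=0$. Let $i$ be the previous indefinite depth and let $\xi$ be the slope of $\Lambda_i(w)$. The slope of $\Lambda_j(w)$ is
\begin{equation}\label{moebius}
p\,\frac{U_{11}\xi-U_{21}}{h-U_{12}\xi},
\end{equation}
with $U$ evaluated at $w_i$. By (a) we have $v(h(w_i))\le\epsilon<1-\epsilon\le v(\xi)$. So the denominator has valuation at most $\epsilon$.
\end{proof}

We say that a disc is of \emph{constant type} if it is regular, or if it is singular and $c$ is constant as a function of $t$. Then $\nu_u\le q$, and $\nu_u$ depends only on the cell of $u$. We scale $\theta_u$ so that $Y_{21}=w^{\nu_u}+\cdots$. For indefinite $u$, let $\eta_u\in\overline\F_p$ be the reduction of $p$ times the coefficient of $w^{p\nu_u}$ in $Y_{21}$. The coefficients of any $Y$ in degrees below $p$ are integral. So \eqref{frob2} with $i=0$ and $j=1$ gives
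\begin{equation}\label{eta}
\eta_u=\begin{cases}0&\text{if }u/p\text{ is definite},\\
h(0)^2/\det U(0)&\text{if }u/p\text{ is indefinite and }\nu_{u/p}=\nu_u.\end{cases}
\end{equation}

\begin{lemma}\label{hasse}
Consider a disc of constant type and an indefinite cell $O$. For $t_u\in O$, the value $\eta_u$ depends only on $t_u\bmod p$, and it is not constant. There is a residue for which $\eta_u\ne0$, $u/p$ is indefinite, and $\nu_{u/p}=\nu_u$.
\end{lemma}

\begin{proof}
Write $(a,b,c)=\beta_O(t_u)$ and $\nu=\nu_u$. We compute with the hypergeometric series $y=w^\nu+\cdots$ in place of $Y_{21}$. Its coefficients below degree $p\nu$ turn out to be integral, so multiplying it by a unit of $R$ with constant term $1$ does not change $\eta_u$.

In a regular disc write $y=\sum y_nw^n/n!$, so that $\eta_u=-y_p$. Replace $(a,b,c)$ by $(a,b,c)+\lambda(k,l,m)$. It suffices to show that $y_p\bmod p$ is a polynomial in $\lambda$ of degree between $1$ and $p-1$, since the last assertion then follows from \eqref{eta}. The normal form of the equation is $y''=(Q_2\lambda^2+Q_1\lambda+Q_0)y$, with
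$$Q_2=\frac{((k+l)z-m)^2+4klz(1-z)}{4z^2(1-z)^2}.$$
The numerator has discriminant $16kl(m-k)(m-l)$. There are three cases, according to the order of $Q_2$ at $z^*$ modulo $p$. In each we differentiate the equation and use induction on $n$.

If the order is zero, $y_p$ has leading term $Q_2(z^*)^{(p-1)/2}\lambda^{p-1}$. If the order is one, $y_n$ has degree at most $2(n-1)/3$. Since $p\equiv1\bmod3$, the leading term of $y_p$ is
$$2\cdot5\cdots(p-2)\,\big(Q_2'(z^*)\lambda^2\big)^{(p-1)/3}.$$
If the order is larger, the discriminant vanishes. The substitutions $a\leftrightarrow b$ and $(a,b)\mapsto(c-a,c-b)$ change $y$ by a unit and preserve \eqref{box}. So we may assume that $l=0$, $k\ne0$ and $kz^*\equiv m$. By the choice of $\gamma$ we then have $qb\in\Z$. Here we use the equation in its usual form, which gives
$$z^*(1-z^*)\,y_{n+2}=\big((a+b+1+2n)z^*-c-n\big)y_{n+1}+(a+n)(b+n)y_n.$$
The coefficient of $y_{n+1}$ does not involve $\lambda$ modulo $p$. So the leading term of $y_p$ is a unit times $(b+1)(b+3)\cdots(b+p-2)\lambda^{(p-1)/2}$. It is non-zero, because $-b$ is congruent to $(p-1)b$, an even integer between $0$ and $p-1$.

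In the singular disc $y=w^\nu F(a',b',1+\nu/e\,|\,w^e)$, where $(a',b')$ is $(a,b)$ if $c>1$ and $(a+1-c,b+1-c)$ if $c<1$. By \eqref{box}, $a'$ and $b'$ lie between $\nu/e$ and $1$ on $O$. Put $n=(p-1)\nu/e$. The first factor in the denominators of the series that is divisible by $p$ is $n+\nu/e=p\nu/e$. So $\eta_u$ is a non-zero constant times $(a')_n(b')_n$. It vanishes for some residue, since $a'$ or $b'$ varies with $t$. Now let $t_u\equiv-r$ for a digit $r$ of $O$. Then $u/p$ lies in $O$, and $-a'$ is congruent to $p-1$ times the value of $a'$ at $r/(p-1)$. This is an integer between $n$ and $p-1$. The same holds for $b'$, so $\eta_u\ne0$.
\end{proof}

\section{Uniqueness}\label{uniqueness}
Our next aim is to show that no disc contains two CM points. Put $T(w,w')=Y(w')Y(w)^{-1}$ and let $\Delta(w,w')$ be its lower left entry. It vanishes exactly when $\xi(w)=\xi(w')$. We shall use pairs of points for which
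\begin{equation}\label{separated}
v(w'^\nu-w^\nu)=v(w'-w)+(\nu-1)\min(v(w),v(w')).
\end{equation}
This holds trivially if $\nu=1$ or $w'=0$. The right hand side is at most $\nu\,v(w'-w)$.

\begin{lemma}\label{transport}
Consider a disc of constant type, and put $\delta=v(w'-w)$.

{\rm(a)} If $\delta>p^{-1/2}$, then $v(T-1)\ge\delta$. If moreover $u$ is indefinite and \eqref{separated} holds for $\nu=\nu_u$, then $\Delta\sim w'^\nu-w^\nu$.

{\rm(b)} Let $U$ be as in \eqref{frob2} with $i$ indefinite, and let \eqref{separated} hold for $\nu=\nu_i$. Then the lower left entry of $U(w')U(w)^{-1}$ is $\sim w'^\nu-w^\nu$, whatever the value of $\delta$.
\end{lemma}

\begin{proof}
As a power series in $w$ and $w'$, the entry $\Delta$ is divisible by $w'-w$, and its lowest homogeneous part is $w'^\nu-w^\nu$. By \eqref{separated}, any \emph{integral} series with these two properties has a value $\sim w'^\nu-w^\nu$. This proves (b), because $U(w)U(0)^{-1}\equiv Y_i(w)$ modulo $w^p$ and $\nu<p$. For (a) we use Taylor's formula $T=\sum B_n(w)(w'-w)^n/n!$, in which the $B_n$ are integral. The terms with $n<p$ form an integral series. Each of the others has valuation at least $p(\delta-1/(p-1))$, which exceeds $q\delta$.
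\end{proof}

\begin{lemma}\label{near}
In a disc of constant type, every CM point satisfies $v(w)>p^{-1/2}$.
\end{lemma}

\begin{proof}
Suppose that $v(w)\le p^{-1/2}$. We choose a conjugate $w'\ne w$ of $w$ over $L_1$. If the wild inertia group moves $w$, we take a conjugate under that group, so that $w'\sim w$. Otherwise $w$ is tamely ramified and the denominator of $2v(w)$ exceeds $q$. Then we can arrange that $w'/w$ reduces to a root of unity of order greater than $q$. In both cases every pair $(w_j,w'_j)$ satisfies \eqref{separated} for all $\nu\le q$. Lemma \ref{rational} gives $\xi_u(w)=\xi_u(w')$ for all $u$ in the set $I$ of indefinite elements of $\cU$.

Put $\delta_j=v(w'_j-w_j)$, so that $\delta_{j+1}\ge\min(p\delta_j,1+\delta_j)$. Let $n$ be the least index with $\delta_n>p^{-1/2}$. By Lemma \ref{transport}(a) we have $n\ge1$. Take $u\in I$. Let $T_j$ and $\Delta_j$ be the transport matrix from $w_j$ to $w'_j$ at depth $j$ and its lower left entry. For indefinite $j<n$ put $d_j=v(w_j'^{\nu_j}-w_j^{\nu_j})$. With $\epsilon=qp^{-1/2}$ we have
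$$\delta_j\le d_j\le q\delta_j\le\epsilon,\qquad d_j<\delta_{j+1}.$$
The matrix $T_j$ maps $\Lambda_j(w)$ to $\Lambda_j(w')$, and Lemma \ref{descent}(b) applies to both lines. So for indefinite $j\le n$,
\begin{equation}\label{small}
v(\Delta_j)\ge1-\epsilon+v(T_j).
\end{equation}
Let $i$ be the largest indefinite depth below $n$. By \eqref{frob2},
\begin{equation}\label{step}
T_i=U(w'_i)\,\widetilde T\,U(w_i)^{-1},\qquad \widetilde T=\Pi_nT_n\Pi_n^{-1}.
\end{equation}
If $v(\widetilde T-1)>d_i$, then $T_i$ is integral and Lemma \ref{transport}(b) gives $v(\Delta_i)=d_i$. This contradicts \eqref{small}. Therefore
\begin{equation}\label{forced}
v(\widetilde T-1)\le d_i.
\end{equation}
Since $v(T_n-1)\ge\delta_n>d_i$, the depth $n$ must be indefinite. This holds for all $u\in I$, so $p^{-n}I=I$. From here on we may therefore take for $u_n$ any element of $I$.

First take $u_n$ and $u_{n-1}$ both in $I$, so that $i=n-1$. By \eqref{small}, $v(\Delta_n)\ge1-\epsilon$. Up to terms of valuation at least $\delta_n$, the only entry of $\widetilde T-1$ is $\Delta_n/p$, in the lower left corner. So $v(T_i)\ge-\epsilon$ and $v(\Delta_i)\ge1-2\epsilon$. On the other hand \eqref{step} gives
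$$\Delta_i=\big(U(w'_i)U(w_i)^{-1}\big)_{21}+\frac{\Delta_n}{p}\cdot\frac{h(w'_i)h(w_i)}{\det U(w_i)}$$
up to terms of valuation at least $\delta_n$. The first term has the smaller valuation $d_i$, so the two terms must cancel to leading order:
\begin{equation}\label{tie}
\frac{w_n'^{\nu_n}-w_n^{\nu_n}}{p}\cdot\frac{h(w'_i)h(w_i)}{\det U(0)}\ \sim\ -(w_i'^{\nu_i}-w_i^{\nu_i}).
\end{equation}
Taking valuations we find
$$\big(p(\nu_n-1)+2\ord h-\nu_i+1\big)\,v(w_i)=1+\delta_i-\delta_n.$$
The right hand side does not depend on $u$, and $\ord h\le\nu_i\le q$. So this equation determines $\nu_n$. By (C3) every indefinite cell occurs as the cell of $u_n$, hence $\nu_u$ is constant on $I$. The equation now determines $\ord h$, and Lemma \ref{hasse} shows that $\ord h=0$. We draw two conclusions from \eqref{tie}. First, by \eqref{eta}, $\eta_u$ takes the same value for all $u$ with $u,u/p\in I$. Second, $v(\Delta_n/p)\ge\delta_{n-1}$ for every $u_n\in I$.

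If there is a definite cell, we can use (C3) to take $u_n\in I$ with $u_{n-1}\notin I$. Then $i\le n-2$ and $v(\widetilde T-1)\ge\delta_{n-1}>d_i$, which contradicts \eqref{forced}. If there is none, then $I=\cU$ and $\eta_u$ is constant, which contradicts Lemma \ref{hasse}.
\end{proof}

\begin{lemma}\label{constant}
A disc of constant type contains at most one CM point.
\end{lemma}

\begin{proof}
Let $w\ne w'$ be two of them. In the singular disc we may take $w'=0$, by Lemma \ref{model}. By Lemma \ref{hasse}, (C1) and (C2), there is a $u$ such that $u_0,\dots,u_4$ are indefinite with the same $\nu$, and $\eta$ is non-zero at $u_0,\dots,u_3$. By Lemmas \ref{near} and \ref{transport}(a), all the slopes $\xi_{u_j}(w)$ and $\xi_{u_j}(w')$ have positive valuation, and
\begin{equation}\label{same}
v\big(\xi_{u_j}(w)-\xi_{u_j}(w')\big)=v(w^\nu-w'^\nu)\qquad(0\le j\le4).
\end{equation}
Use Frobenius at the centre to identify the five spaces $H_{u_j}$. Each of the five Hodge lines of $w$ is one of two CM lines, and the same is true for $w'$. So there are indices $i<j$ whose Hodge lines correspond for both points at once. One step of inverse Frobenius acts on slopes by \eqref{moebius} with $U=U(0)$, followed by $\sigma^{-1}$. As $h(0)$ is a unit, this map preserves the set of slopes of positive valuation and raises the valuation of every difference by one. So the left hand side of \eqref{same} is larger for $j$ than for $i$, a contradiction.
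\end{proof}

\begin{lemma}\label{variable}
If $c$ is not constant in $t$, the centre is the only CM point of the singular disc.
\end{lemma}

\begin{proof}
We choose the bases to consist of eigenvectors for $w\mapsto\zeta_ew$. Then for every $u$ there is a $\lambda_u\in(0,1)$ with $\lambda_u\equiv\pm uc$, equal to $\nu_u/e$ for indefinite $u$, such that
$$Y_{11},Y_{22}\in L_0[[z]],\qquad Y_{21}\in z^{\lambda_u}L_0[[z]],\qquad Y_{12}\in z^{1-\lambda_u}L_0[[z]].$$
Call $u$ \emph{generic} if $\fr{uc}$ and $\fr{up^{-1}c}$ are both at distance at least $2p^{-1/2}$ from $0$ and $1$. By Lemma \ref{equi} the other $u$ have proportion $O(p^{-1/2})$. We claim that for generic $u$ and $v(z)>p^{-1/3}$,
\begin{equation}\label{generic}
v(Y-1)\ge p^{-1/2}v(z),\qquad\text{and}\qquad v(Y_{21})=\lambda_uv(z)\ \text{ if }u\in I.
\end{equation}
Indeed, the differential equation determines each coefficient of $Y$ from the earlier ones by dividing by its exponent. In the first column the exponents of $z$ are $j$ and $j+\lambda_u$, and in the second they are $j$ and $j+1-\lambda_u$. We have $\fr{uc}\equiv-\lfloor p\fr{up^{-1}c}\rfloor$ modulo $p$. So for generic $u$ the non-zero exponents are units as long as $j\le\sqrt p$. In general, the product of those below $J+1$ has valuation at most $2J/(p-1)+\log_p(N(J+1))$. For $J\ge\sqrt p$ this is less than $Jv(z)/2$. Together with \eqref{leading} this proves the claim.

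Let $w\ne0$ be a CM point, and suppose first that $v(z)>p^{-1/3}$. By (C1) and Lemma \ref{equi}, the $u$ for which $u,pu,p^2u$ are all generic and indefinite have proportion at least $\kappa^{-O(1)}$. For such $u$ the three slopes have valuations $\lambda_{p^ju}v(z)$, and two of the three lines correspond under Frobenius. Frobenius at the centre commutes with the automorphism of Lemma \ref{model}, so $U_u(0)$ is a monomial matrix. One step therefore changes the valuation $x$ of a slope into $\pm x\pm1$. It follows that for some $0\le i<j\le2$, one of the numbers $(p^j\pm p^i)uc$ is congruent modulo $\Z$ to $r/v(z)$ with $r\in\Z$, $|r|\le2$. By Lemma \ref{equi} this happens only for a proportion $O(p^{-20})$ of the $u$, a contradiction.

Now suppose that $v(z)\le p^{-1/3}$. Put $z_j=z^{p^j}$ and let $n\ge1$ be the least index with $v(z_n)>p^{-1/3}$. Choose $u\in I$ such that $u_n$ is generic and
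$$x=\lambda_{u_n}v(z_n)\quad\text{satisfies}\quad x\ne\tfrac12,\quad|x-1|>p^{-1/4}.$$
This is possible, because these conditions exclude a proportion $O(p^{-1/4})$ of $\cU$, while $I$ has proportion at least $\kappa^{-O(1)}$. We shall find an indefinite depth $i\le n$ at which
\begin{equation}\label{visible}
v(Y_i(w_i)-1)>0,\qquad 0<v(Y_i(w_i)_{21})<1-p^{-1/4},\qquad v(Y_i(w_i)_{21})\ne\tfrac12.
\end{equation}
If $n$ is indefinite and $x<1$, then $i=n$ will do, by \eqref{generic}. Otherwise let $i$ be the largest indefinite depth below $n$, and put $\widetilde Y=\Pi_nY_n(w_n)\Pi_n^{-1}$. By \eqref{generic},
$$v(\widetilde Y-1)\ge\min\big(p^{-1/2}v(z_n),\,p^{-1/4}\big)>v(z_i).$$
As a power series in $w_i$ we have $\widetilde Y\equiv1$ modulo $w_i^e$. So by \eqref{frob2} the integral matrix $U(w_i)U(0)^{-1}$ agrees with $Y_i$ modulo $w_i^e$. By \eqref{leading} its lower left entry is then $w_i^{\nu_i}$ times a unit of $R$. Hence $v(Y_i(w_i)_{21})=\lambda_{u_i}v(z_i)\le p^{-1/3}$, and \eqref{visible} holds.

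By Lemma \ref{descent}(b) the slope of $\Lambda_i(w)$ has valuation at least $1-p^{-1/3}$. So the slope of $Y_i(w_i)^{-1}\Lambda_i(w)$ has the same valuation as $Y_i(w_i)_{21}$, and this is not in $\frac12\Z$. But this line is defined over $L_1$, by Lemma \ref{rational}.
\end{proof}

\begin{proposition}\label{unique}
Let $z$ be a CM point for $\beta$. Then $z\in W$, the number $z(1-z)$ is a unit, and $z$ is the only CM point in its residue class.
\end{proposition}

\begin{proof}
If $z$ or $1-z$ is not a unit, a permutation of $S$ reduces us to $v(z)>0$. This is excluded by Lemmas \ref{model}, \ref{constant} and \ref{variable}. So $z$ lies in a regular disc, and it is the only CM point there. Its conjugates over $L_0$ are CM points of the same disc, hence $z\in L_0$.
\end{proof}

\section{Admissibility}\label{admissibility}
We return to the cell $O=O_0$ and the polynomial $P$ of \eqref{defP}.

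\begin{proposition}\label{modp}
If $z$ is a CM point for $\beta$, then $P(t,z)\equiv0\bmod p$ as a polynomial in $t$.
\end{proposition}

\begin{proof}
By Proposition \ref{unique} we can work over $W$. For $t\in\Z_p^d$ put $\alpha=\alpha_O(t)$. The connection $\cL(\alpha)$ defines a crystal on the reduction of the logarithmic curve $(\PP^1,S)$, and its crystalline cohomology is $D(\alpha)$, see \cite[Theorems 6.2 and 6.4]{Kato}. The Frobenius pull-back of this crystal has degree $-2p$ and residues $p\alpha$. So it is isomorphic to $\cL(p\alpha)$, and the isomorphism is unique up to a unit. We obtain a semilinear map
$$\Phi_t:D(\alpha)\to D(p\alpha).$$
Modulo $p^2$ the crystal depends only on $t\bmod p^2$. By functoriality the same is true of $\Phi_t$ modulo $p^2$, up to a unit. The space $\overline D=D(p\alpha)/p$ does not depend on $t$ at all.

Let $r$ be a digit of $O$. Then
$$\alpha_O(pt-r)=p\alpha-\mu,\qquad \mu=(p-1)\,\alpha_O\big(r/(p-1)\big)\in\{1,\dots,p-2\}^4.$$
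The numbers $p\alpha_i-j$ with $0<j<p$ are units. So by (D2) the inclusion of sheaves induces an isomorphism $\iota_r:D(p\alpha)\to D(p\alpha-\mu)$. Pulling back the Hodge line and reducing modulo $p$, we get a line $\ell_r\subset\overline D$ that depends only on $r$.

Now let $t=t_u\in O$. The Frobenius of $X$ induces a horizontal map from $\cL(p\alpha)$ to $\cL(\fr{p\alpha})$ that is an isomorphism outside $S$. Such a map is a unit times the inclusion. Hence the crystalline Frobenius $H_u\to H_{pu}$ is, up to a unit, $\Phi_t$ followed by the isomorphism that (D2) provides. This isomorphism is $\iota_r$ when $t_{pu}=pt-r\in O$. In particular $\Phi_t(\omega_u)/p$ and $\Phi_t(\theta_u)$ form a basis of $D(p\alpha)$. Let $f_t$ and $g_t$ be the lines that they span in $\overline D$. These lines depend only on $t\bmod p^2$, and $g_t$ does not depend on the choice of $\theta_u$.

Suppose that $P(t,z)\not\equiv0$. The digits fill a box whose side is much larger than $\deg P$ and $|\tau|$. So there are digits $r_0,\ r_0-\tau,\ r_0-2\tau$ with $P(-r_0,z)\not\equiv0$. Their exponents $p\alpha-\mu$ are congruent to $\alpha_O(-r_0)+j\gamma$ for $j=0,1,2$. By the definition of $P$, the three corresponding lines in $\overline D$ are pairwise distinct. So among these three digits we can choose $r$, and then $r'$, such that
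$$\ell_r\ne f_0,\qquad \ell_{r'}\notin\{f_{-r},\,g_{-r}\}.$$
By (C2), applied to $u/p^2$, there is a $u$ with $t_u\in(O+r'+pr)/p^2$ and $t_u\equiv0\bmod p^2$. Then $t_u$, $t_{pu}=pt_u-r$ and $t_{p^2u}=pt_{pu}-r'$ all lie in $O$, and $t_{pu}\equiv-r\bmod p^2$.

In $H_{pu}$, the Hodge line and the Frobenius image of the Hodge line of $H_u$ are both CM lines, by Lemma \ref{rational}. Their reductions $\ell_r$ and $f_0$ are different. So they are the two CM lines, and they are spanned by a basis $\omega_{pu},\theta_{pu}$. Applying Frobenius once more, we see that the CM lines of $H_{p^2u}$ reduce to $f_{-r}$ and $g_{-r}$. But the Hodge line of $H_{p^2u}$ is a CM line, and it reduces to $\ell_{r'}$. This is a contradiction.
\end{proof}

We have now collected everything that the main result requires.

\begin{theorem}\label{main}
There is an absolute constant $N_0$ with the following property. Let $\beta\in\Q^3$ be non-resonant of level $N>N_0$, and let $z\ne0,1$ be algebraic. Then $A(\beta,z)$ has complex multiplication if and only if $\beta$ is dihedral, or there are $\beta'\in\beta+\Z^3$ and a non-zero shift vector for which $(\beta',z)$ is admissible.
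\end{theorem}

\begin{remark}
Every cyclic cover of $\PP^1$ that is branched at exactly four points is one of the curves $X$. So the condition in the theorem is necessary for such a cover, of degree greater than $N_0$, to have a Jacobian with complex multiplication.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
The condition is sufficient by Proposition \ref{converse}. Conversely, let $z$ be a CM point and suppose that $\beta$ is not dihedral. We claim that there is an algebraic number $z_0$ in the residue class of $z$ with $P(t,z_0)=0$ for all $t$. If $P=0$ we take $z_0=z$. Otherwise Proposition \ref{modp} and the condition $p\nmid\rho$ give $G(z)\equiv0\bmod p$. As $G$ is primitive, it has a root $z_0$ in the residue class of $z$, and the claim follows. By Proposition \ref{unique}, $z_0\ne0,1$.

Put $\beta'=\beta_{O_0}(t_1)$, which lies in $\beta+\Z^3$. At $z=z_0$, one of the three factors in \eqref{defP} vanishes identically on the line $t_1+\lambda\tau$. So $(\beta',z_0)$ is admissible for $\gamma$ or for $2\gamma$. By Proposition \ref{converse}, $z_0$ is a CM point for $\beta$. By Proposition \ref{unique}, $z_0=z$.
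\end{proof}

\section{Special values}
We give two applications. The passage from values to CM points in the first one follows Wolfart \cite{Wo}. We write $B$ for the Beta function.

\begin{corollary}\label{values}
Let $\beta\in\Q^3$ be non-resonant and not dihedral, of level greater than $N_0$, with $c\notin\Z_{\le0}$. Let $z\ne0,1$ be algebraic. Suppose that
$$F(a,b,c\,|\,z)=\frac{\Gamma(c)}{\Gamma(b)\Gamma(c-b)}\sum_jA_j\,B(r_j,s_j)$$
with finitely many $A_j\in\overline\Q$ and $r_j,s_j\in\Q\setminus\Z$. This is the case, for example, when $F(a,b,c\,|\,z)$ is algebraic. Then $(\beta',z)$ is admissible for some $\beta'\in\beta+\Z^3$ and some shift vector.
\end{corollary}

\begin{proof}
By Theorem \ref{main} it suffices to show that $A$ has complex multiplication. Suppose that it does not. Then $A$ has no abelian subvariety stable under $\zeta_N$ other than $0$ and $A$, and so it has no CM factor.

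Up to an algebraic factor, $B(b,c-b)F(\beta\,|\,z)$ is the period of $K\,dx$ over a Pochhammer cycle. The class of $K\,dx$ in $H_1$ is non-zero by (D1) and (D2). The class of the cycle in $H_1(A,\Q)$ is non-zero, because $F$ does not vanish identically. Each $B(r_j,s_j)$ is an algebraic multiple of $\pi$ or of a period of a Fermat Jacobian, and those Jacobians have complex multiplication. So the hypothesis says that a de Rham class has period zero over a cycle on $A\times J$, where $J$ is a product of CM abelian varieties and copies of ${\mathbb G}_m$.

We apply W\"ustholz's analytic subgroup theorem in the following form \cite[Chapter 9]{HW}. If an algebraic de Rham class on a semi-abelian variety over $\overline\Q$ has period zero over a rational cycle, then the cycle comes from a connected algebraic subgroup on which the class vanishes. Since $A$ and $J$ have no common factor, this subgroup is a product $A'\times J'$. Here $A'\ne0$, and $K\,dx$ vanishes on $A'$. Being an eigenvector of $\zeta_N$, it vanishes on $\sum_i\zeta_N^iA'=A$, a contradiction.
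\end{proof}

In the situation of Corollary \ref{values}, contiguity expresses the given value through $F(\beta'\,|\,z)$ and $F'(\beta'\,|\,z)$, and the first of these belongs to a one-parameter $\Gamma$-evaluation in the sense of \cite{BF}.

Call $\beta$ \emph{arithmetic} if, for some $u\in(\Z/N\Z)^\times$, the projective monodromy group of $u\beta$ is finite or is an arithmetic Fuchsian group. Formula \eqref{isolated} belongs to this case.

\begin{corollary}\label{finite}
Consider the pairs $(\beta\bmod\Z^3,\,z)$ in which $\beta\in\Q^3$ is non-resonant and not arithmetic, and $z\in\overline\Q\setminus\{0,1\}$ is a CM point for $\beta$. All but finitely many of them are represented by admissible quadruples. In particular this holds for the pairs at which $F(\beta\,|\,z)$ has an evaluation as in Corollary \ref{values}.
\end{corollary}

\begin{proof}
Dihedral triples have finite monodromy. So by Theorem \ref{main} the exceptions have level at most $N_0$, which leaves finitely many classes $\beta$. Fix one of them. Its monodromy is infinite, so some $u$ is indefinite \cite{BH}, and by (D1) the family $A(\beta,z)$ traces out a curve in the moduli space of abelian varieties. If there were infinitely many CM points, this would be a Shimura curve, by \cite{Ts}. The period map of $H_u$ would identify the symmetric domain of that curve with a disc. The projective monodromy group of $u\beta$ would then be an arithmetic Fuchsian group, contrary to the assumption. The last statement follows from the proof of Corollary \ref{values}, which derives complex multiplication at any level.
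\end{proof}

\end{document}
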